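\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H}
\newcommand\g{\mathfrak g}
\newcommand\gl{\mathfrak{gl}}
\newcommand\oo{\mathfrak o}
\newcommand\spp{\mathfrak{sp}}
\newcommand\kk{\mathfrak k}
\newcommand\pp{\mathfrak p}
\newcommand\nn{\mathfrak n}
\newcommand\lev{\mathfrak l}
\newcommand\A{\mathcal A}
\newcommand\II{\mathcal I}
\newcommand\bm{\mathbf m}
\newcommand\bd{\mathbf d}
\newcommand\la{\lambda}
\newcommand\de{\delta}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Cl{\operatorname{Cl}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\tr{\operatorname{tr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ev{\operatorname{ev}}
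\newcommand\re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Yangians and real general linear groups]{Involutive representation spaces, Yangians, and real general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The centralizer construction produces the Yangians of type A and the twisted Yangians. We give a version of it that produces Drinfeld's Yangians of types B, C, and D. It starts from the space of self-adjoint matrices, an involutive representation space which is coisotropic rather than Poisson.

The construction yields exact functors from Harish-Chandra modules over the quaternionic and real general linear groups to finite-dimensional modules over $Y(\spp_{2n})$ and $Y(\oo_{2n})$, respectively. These functors turn parabolic induction into tensor product, send irreducible modules to irreducible modules or zero, and reach every finite-dimensional irreducible module. Hence the decomposition numbers of these Yangians are decomposition numbers of real groups. For $Y(\spp_{2n})$ we obtain a closed formula for all irreducible characters in terms of Kazhdan--Lusztig--Vogan polynomials.
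\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All vector spaces and algebras below are complex. Real Lie groups enter only through their Harish-Chandra modules, which are assumed to have finite length.

\subsection{Involutive representation spaces}

Fix a sign $\eps=\pm1$. Let $V$ be a space of dimension $N$ with a nondegenerate bilinear form such that $\langle u,v\rangle=\eps\langle v,u\rangle$. We write $X\mapsto X^\tau$ for transposition with respect to the form and $K$ for the isometry group, which is orthogonal or symplectic. Then $\gl(V)=\kk\oplus\pp$, where
$$
\kk=\{X: X^\tau=-X\}=\operatorname{Lie}K,\qquad \pp=\{X: X^\tau=X\}.
$$

Let $A$ be an associative algebra with an involutive antiautomorphism $\phi$. Olshanski and Safonkin \cite{OS} consider the space $\Rep^{\phi,\tau}(A,N)$ of homomorphisms $A\to\End V$ that intertwine $\phi$ and $\tau$. They prove that it acquires a Poisson structure from any double Poisson bracket on $A$ that is \emph{adapted} to $\phi$.

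\begin{example}\label{ex1}
Take $A=\C[\alpha]$ with the bracket $\{\!\!\{\alpha,\alpha\}\!\!\}=1\otimes\alpha-\alpha\otimes1$, which induces the Lie--Poisson structure on $\gl(V)$. The involutions $\phi^-(\alpha)=-\alpha$ and $\phi^+(\alpha)=\alpha$ give the spaces $\kk$ and $\pp$. The bracket is adapted to $\phi^-$ only, so the theorem of \cite{OS} does not apply to $\pp$. Instead, $\pp$ is coisotropic: it is the zero fiber of the moment map for the action of $K$ on $\gl(V)$.
\end{example}

This paper is about the second of these two spaces.

\subsection{Yangians and the centralizer construction}\label{sect1.2}

The source of \cite{OS} is the centralizer construction. Applied to $U(\gl(V))$ with $N\to\infty$, it gives the Yangians of type A \cite{O89}. Applied to $U(\kk)$, which quantizes the space attached to $\phi^-$, it gives the twisted Yangians \cite{O92}, \cite{MO}. Drinfeld's Yangians of the orthogonal and symplectic Lie algebras are different algebras, and they are absent from the list of known cases in \cite[section 1.1]{O24}. We show that they are attached to $\phi^+$.

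Let $W$ be a second space with a nondegenerate form of the \emph{same} sign $\eps$, and let $\g=\oo(W)$ or $\spp(W)$ be its Lie algebra of isometries. We assume $\dim W\ge5$ if $\eps=1$, and $\dim W\ge2$ if $\eps=-1$. Let $\Omega\in\g\otimes\g$ be the Casimir tensor of the form $\frac12\tr(xy)$. The Yangian $Y=Y(\g)$ is the Hopf algebra of \cite{D85}. It is generated by elements $x$ and $J(x)$, linear in $x\in\g$. The elements $x$ are primitive, and
\begin{equation}\label{coprod}
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega].
\end{equation}

We recall Drinfeld's classification (\cite{D88}, \cite[section 12.1]{CP}). The finite-dimensional irreducible $Y$-modules whose highest $\g$-weight is the fundamental weight $\varpi_i$ form a family $L_i(\nu)$, $\nu\in\C$. We normalize $\nu$ by requiring that $J(h)=\nu h$ on the highest vector, for $h$ in the Cartan subalgebra. For a finite multiset $\bd$ of pairs $(i,\nu)$, put
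$$
T(\bd):=\bigotimes_{(i,\nu)\in\bd}L_i(\nu),
$$
with the factors in order of decreasing $\re\nu$. Let $L(\bd)$ be the composition factor of $T(\bd)$ containing its highest $\g$-weight. Then $\bd\mapsto L(\bd)$ is a bijection onto the set of classes of finite-dimensional irreducible $Y$-modules.

\subsection{The algebras $\A(V)$}

The product form on $E:=V\otimes W$ is symmetric. Let $\Cl(E)$ be the Clifford algebra with relations $ef+fe=\langle e,f\rangle$. For dual bases $\{e_r\}$, $\{e^r\}$ of $E$, the formula
$$
\si(Z):=\tfrac12\sum_r(Ze_r)e^r,\qquad Z\in\oo(E),
$$
defines a Lie algebra homomorphism $\oo(E)\to\Cl(E)$, and $[\si(Z),e]=Ze$. Note that $\oo(E)$ contains $\kk\otimes1$ and $\pp\otimes\g$.

\begin{definition}
Put $B:=U(\gl(V))\otimes\Cl(E)$. Let $\II\subset B$ be the left ideal generated by the elements
$$
\widehat k:=k\otimes1+1\otimes\si(k\otimes1),\qquad k\in\kk.
$$
We set $\A(V):=B^K/\II^K=(B/\II)^K$.
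\end{definition}

Elements of $B^K$ commute with all $\widehat k$, so $\A(V)$ is an algebra. Choose bases $\{X_r\}$, $\{X^r\}$ of $\pp$ that are dual under the trace form, and put
$$
j(x):=\sum_rX_r\otimes\si(X^r\otimes x)\in B^K,\qquad x\in\g.
$$

\begin{theorem}\label{thmA}
Let $\g$ be of type B, C, or D.

{\rm(i)} For each $V$ there is an algebra homomorphism
$$
\pi_V:Y(\g)\to\A(V),\qquad x\mapsto1\otimes\si(1\otimes x),\quad J(x)\mapsto j(x).
$$

{\rm(ii)} The algebra $\A(V)$ is generated by $\pi_V(Y)$ and the image of the center of $U(\gl(V))$.

{\rm(iii)} The kernels of the maps $\pi_V$, for all $V$, have zero intersection.
\end{theorem}

\subsection{The main result}\label{sect1.4}

Now let $\dim W=2n$, so that $\g$ is of type $C_n$ or $D_n$. Let $G$ be the real form of $\GL(V)$ whose maximal compact subgroup has complexification $K$:
$$
G=\GL(N/2,\HH)\ \text{ for }\g=\spp_{2n},\qquad G=\GL(N,\R)\ \text{ for }\g=\oo_{2n}.
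$$
Fix a maximal isotropic subspace $W_+\subset W$. The spinor module $S:=\Lambda(V\otimes W_+)$ satisfies $\Cl(E)=\End S$. The group $K$ acts on $S$ through $V$, and the differential of this action is $k\mapsto\si(k\otimes1)$. For a Harish-Chandra module $M$ over $G$, put
$$
F(M):=(M\otimes S)^K.
$$
This is a finite-dimensional module over $\A(V)$, hence over $Y$. We let $N$ vary and write $M_1\times M_2$ for normalized parabolic induction.

The irreducible Harish-Chandra modules are built from the following \emph{basic} ones, where $l=1,2,\dots$ and $\nu\in\C$.
\begin{itemize}
\item For $\HH$: the $l$-dimensional irreducible modules $\de(l,\nu)$ over $\GL(1,\HH)$.
\item For $\R$: the relative discrete series $\de(l,\nu)$ of $\GL(2,\R)$, and the characters $|\cdot|^\nu$ and $\operatorname{sgn}|\cdot|^\nu$ of $\GL(1,\R)$.
\end{itemize}
In both cases $\de(l,\nu)$ has infinitesimal character $\{\nu+l/2,\nu-l/2\}$. For a multiset $\bm$ of basic modules, let $I(\bm)$ be their product in order of decreasing $\re\nu$, and let $Q(\bm)$ be its Langlands quotient.

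Put $\kappa:=n-\eps$. Call $\bm$ \emph{admissible} if $l\le\kappa$ for each $\de(l,\nu)\in\bm$. For such $\bm$ we define a multiset $\bd(\bm)$ as follows. Each $\de(l,\nu)$ with $l<\kappa$ is replaced by $(\kappa-l,\nu)$, and each $\de(\kappa,\nu)$ is deleted. The character $\operatorname{sgn}^e|\cdot|^\nu$ is replaced by $(i,\nu)$, where $\varpi_i$ is the highest weight of the half-spin module formed by the elements of parity $e$ in $\Lambda W_+$. Every $\bd$ arises in this way.

\begin{theorem}\label{thmB}
{\rm(i)} The functor $F$ is exact, and there is a natural isomorphism of $Y$-modules $F(M_1\times M_2)\simeq F(M_1)\otimes F(M_2)$.

{\rm(ii)} If $M$ has an infinitesimal character, then every $Y$-submodule of $F(M)$ equals $F(M')$ for a submodule $M'\subset M$.

{\rm(iii)} If $\bm$ is admissible, then
$$
F(I(\bm))\simeq T(\bd(\bm)),\qquad F(Q(\bm))\simeq L(\bd(\bm)).
$$
Otherwise both modules are zero. In particular, every finite-dimensional irreducible $Y$-module is the image of an irreducible Harish-Chandra module.

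{\rm(iv)} If $\bm$ and $\bm'$ are admissible and have the same infinitesimal character, then
$$
[T(\bd(\bm)):L(\bd(\bm'))]=[I(\bm):Q(\bm')].
$$
The module $T(\bd(\bm))$ has no other composition factors.
\end{theorem}

In type B one would have to pass to a double cover of $\GL(N,\R)$. We do not do this here, so in that type only Theorem \ref{thmA} is proved.

\subsection{The character formula in type C}\label{sect1.5}

Let $\g=\spp_{2n}$. For $a,b\in\C$ with $a-b\in\Z_{\ge0}$, define an element of the Grothendieck ring of $Y$ by
$$
\chi(a,b):=\begin{cases}
\bigl[L_{n+1-a+b}\bigl(\frac{a+b}2\bigr)\bigr],&1\le a-b\le n,\\
1,&a-b=n+1,\\
0,&\text{otherwise.}
\end{cases}
$$

The orbits $O_y$ of $\Sp(V)$ on complete flags in $V$ are indexed by the fixed-point-free involutions $y\in\mathfrak S_N$. A flag lies in $O_y$ if it has an adapted basis in which $\langle v_r,v_s\rangle\ne0$ exactly when $s=y(r)$. The codimension of $O_y$ is $c(y)=\frac12(\ell(y)-N/2)$, where $\ell$ is the length. Let $P_{y,z}(q)$ be the Kazhdan--Lusztig--Vogan polynomial \cite{LV}. Thus $P_{y,z}(1)$ is the total dimension of the local intersection cohomology of $\overline{O_z}$ at a point of $O_y$.

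Given $\bd$ with $N/2$ members, replace each $(i,\nu)\in\bd$ by the pair of numbers $\nu\pm\frac12(n+1-i)$. Call $\bd$ \emph{integral} if these $N$ numbers are congruent modulo $\Z$. In that case list them as $\la_1,\dots,\la_N$ with $\la_r-\la_{r+1}\ge0$. Let $z$ be the longest involution for which the pairs $(\la_r,\la_{z(r)})$, $r<z(r)$, are the given ones.

\begin{theorem}\label{thmC}
For integral $\bd$,
\begin{equation}\label{char}
[L(\bd)]=\sum_y(-1)^{c(y)-c(z)}P_{y,z}(1)\prod_{r<y(r)}\chi(\la_r,\la_{y(r)}).
\end{equation}
For arbitrary $\bd$, the module $L(\bd)$ is the tensor product of the modules attached to the maximal integral parts of $\bd$.
\end{theorem}

The module $L_i(\nu)$ is the $i$th fundamental $\g$-module with $J(x)$ acting as $\nu x$. So \eqref{char} gives the character, and also the $q$-character, of every finite-dimensional irreducible module.

\subsection{Earlier work}

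In type A, a functor from the category $\mathcal O$ to modules over the Yangian comes from the work of Drinfeld \cite{D86} and Arakawa--Suzuki \cite{AS}. Arakawa \cite{Ar} derived a character formula from it. Khoroshkin and Nazarov \cite{KN} related this functor to the centralizer construction by Howe duality and treated the twisted Yangians. These results are our model.

Etingof--Freund--Ma \cite{EFM} and Ciubotaru--Trapa \cite{CT} constructed functors from Harish-Chandra modules to modules over graded Hecke algebras. Our treatment of induced modules is of the same kind as in \cite{CT}. In the orthogonal case, the closest work known to us is that of Bodish and Kalmykov \cite{BK}. They use the same spinor module to match Knizhnik--Zamolodchikov and dynamical operators for $\oo_{2n}$ with operators attached to the symmetric pair $(\GL_N,\operatorname{O}_N)$. A different Schur--Weyl duality, based on quiver Hecke algebras, is due to Kang, Kashiwara, and Kim \cite{KKK}.

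Irreducible characters in the simply-laced types are given by quiver varieties (Nakajima \cite{N}, Varagnolo \cite{Va}). For the other quantum loop algebras, Hernandez \cite{H04} conjectured an algorithm based on $(q,t)$-characters. It was established in type B in \cite{FHOO} and, more recently, in type C by Fujita and Qin \cite{FQ}. We use none of these results. To our knowledge, the homomorphisms $\pi_V$, the correspondence with real groups at the level of modules, and formula \eqref{char} are new.

\subsection{Organization of the paper}

Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC} are proved in Sections \ref{sect2}, \ref{sect3}, and \ref{sect4}. The only substantial computation is Proposition \ref{key}. Section \ref{sect5} gives a branching rule, a Pfaffian formula, and a consequence for real groups.

\section{The centralizer construction for $Y(\g)$}\label{sect2}

\subsection{Preliminaries}

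The shape of the defining relations of $Y$ will not be needed. Besides \eqref{coprod}, we use three known facts.

\begin{itemize}
\item[(Y1)] For each $\nu\in\C$, the assignment $x\mapsto x$, $J(x)\mapsto J(x)+\nu x$ is an automorphism of $Y$ \cite{D85}.

\item[(Y2)] The trivial module, the spin and half-spin modules of $\oo(W)$, and all fundamental modules of $\spp(W)$ extend to $Y$ with $J(x)=0$ (\cite[Theorem 7]{D85}, \cite[section 12.1]{CP}).

\item[(Y3)] For the filtration with $\deg x=0$ and $\deg J(x)=1$, one has $\gr Y\simeq U(\g[u])$, and $J(x)$ corresponds to $xu$ \cite{Lev}.
\end{itemize}

We also need the skew Howe duality \cite{Howe} for $\eps=-1$ and $\dim W=2n$:
\begin{equation}\label{howe}
S\simeq\bigoplus_\mu V^K_\mu\otimes V^\g_{\mu^\dagger},\qquad \mu^\dagger_i:=N/2-\mu'_{n+1-i}.
\end{equation}
Here $\mu$ runs over the Young diagrams with at most $N/2$ rows and $n$ columns, $\mu'$ is the transposed diagram, and the subscripts are highest weights. For $N=2$, the $l$-dimensional module of $K$ is paired with the $\g$-module of highest weight $\varpi_{n+1-l}$, where $1\le l\le n+1$ and $\varpi_0=0$.

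Filter $B$ by the degree in $U(\gl(V))$, with $\Cl(E)$ in degree $0$. The symbol of $\widehat k$ is $k$, so the PBW theorem gives $\gr(B/\II)=S(\pp)\otimes\Cl(E)$. Using the trace form, we obtain
\begin{equation}\label{gr}
\gr\A(V)=\{\text{$K$-equivariant polynomial maps }\pp\to\Cl(E)\},
\end{equation}
with pointwise multiplication. The symbol of $j(x)$ is the map $X\mapsto\si(X\otimes x)$.

We say that $V$ has \emph{rank one} if $N=1$ for $\eps=1$, or $N=2$ for $\eps=-1$. In that case $\pp$ consists of scalars. In general, the eigenspaces of a generic element of $\pp$ split $V$ into an orthogonal sum of spaces of rank one.

\subsection{The Harish-Chandra homomorphism}\label{sect2.2}

The following construction is a version of a classical one, see \cite{Lep}. Let $V=V_1\oplus V_2$ be an orthogonal decomposition. Objects attached to $V_s$ carry the subscript $s$. Put
$$
\lev:=\gl(V_1)\oplus\gl(V_2),\qquad \nn:=\Hom(V_2,V_1),\qquad B_\lev:=U(\lev)\otimes\Cl(E).
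$$
Let $\II_\lev\subset B_\lev$ be the left ideal generated by the $\widehat k$ with $k\in\kk_1\oplus\kk_2$. Since $\gl(V)=\nn\oplus\pp_1\oplus\pp_2\oplus\kk$, the PBW theorem shows that the natural map
$$
B_\lev/\II_\lev\to B/(\nn B+\II)
$$
is bijective. Thus each $b\in B^K$ is congruent modulo $\nn B+\II$ to a $(K_1\times K_2)$-invariant element $b_\lev\in B_\lev$, unique modulo $\II_\lev$. As $-1\in K_s$, such invariants are even in both Clifford factors. So $b_\lev$ defines an element of the ordinary tensor product $\A(V_1)\otimes\A(V_2)$.

The half-sum of the roots of $\nn$ is the character
$$
\rho:=\tfrac12N_2\tr_{V_1}-\tfrac12N_1\tr_{V_2}
$$
of $\lev$. The automorphism of $B_\lev$ given by $X\mapsto X+\rho(X)$ preserves $\II_\lev$. Let $\gamma(b)\in\A(V_1)\otimes\A(V_2)$ be the result of applying it to $b_\lev$.

\begin{lemma}\label{inj}
The map $\gamma:\A(V)\to\A(V_1)\otimes\A(V_2)$ is an injective algebra homomorphism.
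\end{lemma}

\begin{proof}
Let $b,b'\in B^K$. Since $\II b'\subset\II$, we have $bb'\equiv b_\lev b'$ modulo $\nn B+\II$. Since $\lev$ normalizes $\nn$, we have $b_\lev b'\equiv b_\lev b'_\lev$. Hence $\gamma$ is multiplicative.

The map $\gamma$ preserves the filtrations. In terms of \eqref{gr}, the map $\gr\gamma$ is restriction from $\pp$ to $\pp_1\oplus\pp_2$. It is injective because $K\cdot(\pp_1\oplus\pp_2)$ is dense in $\pp$.
\end{proof}

\subsection{The coproduct}

For $x\in\g$ and $s=1,2$, put $x^{(s)}:=\si(1_{V_s}\otimes x)$. Let $\Omega^{(12)}$ be the image of $\Omega$ under $x\otimes y\mapsto x^{(1)}y^{(2)}$.

\begin{proposition}\label{key}
We have $\gamma(j(x))=j_1(x)+j_2(x)+\frac12[x^{(1)},\Omega^{(12)}]$.
\end{proposition}

\begin{proof}
Choose bases $\{v_a\},\{v^a\}$ of $V_1$, bases $\{u_b\},\{u^b\}$ of $V_2$, and bases $\{w_i\},\{w^i\}$ of $W$, dual in the sense that $\langle v^a,v_{a'}\rangle=\de_{aa'}$, and likewise for the other two pairs. Put
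$$
n_{ab}:=v_a\langle u^b,\cdot\,\rangle\in\nn,\qquad n^{ab}:=u_b\langle v^a,\cdot\,\rangle.
$$
Then $(n^{ab})^\tau=v^a\langle\,\cdot\,,u_b\rangle$. The elements
$$
X_{ab}:=n_{ab}+n_{ab}^\tau,\qquad X^{ab}:=\tfrac12\bigl(n^{ab}+(n^{ab})^\tau\bigr)
$$
form dual bases of the orthogonal complement of $\pp_1\oplus\pp_2$ in $\pp$. Write $X_{ab}=2n_{ab}-k_{ab}$, where $k_{ab}:=n_{ab}-n_{ab}^\tau\in\kk$. Modulo $\nn B+\II$ we get
\begin{equation}\label{eqC}
j(x)\equiv j_1(x)+j_2(x)+C,\qquad C:=\sum_{a,b}\si(X^{ab}\otimes x)\,\si(k_{ab}\otimes1).
\end{equation}

For $Z\in\Hom(E_2,E_1)$ and dual bases $\{f_r\},\{f^r\}$ of $E_2$, one has $\si(Z-Z^\tau)=\sum_r(Zf_r)f^r$. Taking $Z=(n^{ab})^\tau\otimes x$ and $Z=n_{ab}\otimes1$, we find
\begin{align*}
\si(X^{ab}\otimes x)&=\tfrac12\sum_m(v^a\otimes xw^m)(u_b\otimes w_m),\\
\si(k_{ab}\otimes1)&=\sum_i(v_a\otimes w_i)(u^b\otimes w^i).
\end{align*}
Elements of $E_1$ anticommute with elements of $E_2$, so
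\begin{equation}\label{eqC2}
C=-\tfrac12\sum_{i,m}\Bigl(\sum_a(v^a\otimes xw^m)(v_a\otimes w_i)\Bigr)\Bigl(\sum_b(u_b\otimes w_m)(u^b\otimes w^i)\Bigr).
\end{equation}

For $Z\in\End W$, put $Z^\flat:=Z-Z^\tau\in\g$. We claim that, for $w,w'\in W$,
\begin{equation}\label{quad}
\sum_a(v^a\otimes w)(v_a\otimes w')=\tfrac12N_1\langle w,w'\rangle-\bigl(w'\langle w,\cdot\,\rangle\bigr)^{\flat\,(1)}.
\end{equation}
Indeed, $ef=\frac12\langle e,f\rangle+\frac12[e,f]$, which gives the scalar term. The rest lies in $\si(\oo(E_1))$ and is determined by its commutator with $v\otimes w''\in E_1$. That commutator equals
$$
v\otimes\bigl(w\langle w'',w'\rangle-w'\langle w,w''\rangle\bigr),
$$
as required. The same formula holds for $V_2$.

Let $e_{im}:=w_i\langle w^m,\cdot\,\rangle$ be the matrix units and $x_{im}:=\langle w^i,xw_m\rangle$ the entries of $x$. We apply \eqref{quad} to both inner sums of \eqref{eqC2}. In the second sum we first exchange the two factors, using the Clifford relation. The result is
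$$
C=-\tfrac12\sum_{i,m}\Bigl((e_{im}x)^{\flat\,(1)}-\tfrac12N_1x_{mi}\Bigr)\Bigl(e_{mi}^{\flat\,(2)}+\tfrac12N_2\de_{im}\Bigr).
$$
The scalar term vanishes because $\tr x=0$. Since $x^\flat=2x$, the linear terms add up to $-\frac12N_2x^{(1)}+\frac12N_1x^{(2)}$.

To find the quadratic term, pair the second factor of $\sum_{i,m}(e_{im}x)^\flat\otimes e_{mi}^\flat$ with $y\in\g$. As $\frac12\tr(e_{mi}^\flat y)=y_{im}$, this gives $(yx)^\flat=-[x,y]$. So this tensor equals $-[x\otimes1,\Omega]$, and
$$
C=\tfrac12[x^{(1)},\Omega^{(12)}]-\tfrac12N_2x^{(1)}+\tfrac12N_1x^{(2)}.
$$
Finally, the shift by $\rho$ adds $\frac12N_2x^{(1)}$ to $j_1(x)$ and $-\frac12N_1x^{(2)}$ to $j_2(x)$. This cancels the linear terms in \eqref{eqC}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

(i) For $V=0$, the map $\pi_V$ is the counit. Let $V$ have rank one, and let $\nu$ denote the central element $N^{-1}1_V$ of $\gl(V)$. Then
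\begin{equation}\label{rankone}
\A(V)=\C[\nu]\otimes\Cl(E)^K,\qquad j(x)=\nu\otimes\si(1\otimes x).
\end{equation}
Consider $\Cl(E)$ as a $\g$-module under left multiplication. For $\eps=1$ it is a sum of spin or half-spin modules. For $\eps=-1$ it is a sum of copies of $S$, hence of fundamental and trivial modules by \eqref{howe}. By (Y1) and (Y2), the relations of $Y$ hold for every numerical value of $\nu$. Therefore they hold in $\A(V)$.

For larger $V$, write $V=V_1\oplus V_2$ with nonzero summands and use induction. By Proposition \ref{key} and \eqref{coprod}, the map $\gamma$ sends the proposed images of $x$ and $J(x)$ to their images under the homomorphism $(\pi_{V_1}\otimes\pi_{V_2})\circ\Delta$. Since $\gamma$ is injective, the relations of $Y$ hold in $\A(V)$. Thus $\pi_V$ exists, and for every orthogonal decomposition of $V$,
\begin{equation}\label{compat}
\gamma\circ\pi_V=(\pi_{V_1}\otimes\pi_{V_2})\circ\Delta.
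\end{equation}

(ii) Let $\A'\subset\A(V)$ be the subalgebra in question. We show that $\gr\A'=\gr\A(V)$. The center of $U(\gl(V))$ contributes the symbols $\tr X^k$. For $X\in\pp$, all powers of $X$ lie in $\pp$, and
\begin{equation}\label{curr}
[\si(X^k\otimes x),\si(X\otimes y)]=\si(X^{k+1}\otimes[x,y]).
\end{equation}
Since $[\g,\g]=\g$, the algebra $\gr\A'$ contains all maps $X\mapsto\si(X^k\otimes x)$.

To see that these elements generate \eqref{gr}, filter $\Cl(E)$ by degree. This replaces \eqref{gr} by $(S(\pp)\otimes\Lambda E)^K$. By the first fundamental theorem for the full orthogonal or symplectic group, the latter space is spanned by complete contractions of the indices belonging to $V$. Such a contraction is a product of closed chains $\tr X^k$ and open chains
$$
\sum_a(X^kv^a\otimes w)\wedge(v_a\otimes w'),
$$
where $\{v_a\},\{v^a\}$ are now dual bases of $V$. Under $\Lambda^2E\simeq\oo(E)$, an open chain corresponds to $X^k\otimes x$ for some $x\in\g$. This proves (ii).

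(iii) By (Y3) and \eqref{curr}, the map $\gr\pi_V$ sends $xu^k$ to $\si(X^k\otimes x)$. Write $V$ as an orthogonal sum of $r$ spaces $V_s$ of rank one, and restrict to $X=\sum_s\nu_s1_{V_s}$. We obtain the homomorphism
$$
\theta_r:xu^k\mapsto\sum_{s=1}^r\nu_s^kx^{(s)}
$$
defined on $U(\g[u])$. It is the composition of the iterated coproduct with $\theta_1^{\otimes r}$. Hence $\bigcap_{r\ge0}\ker\theta_r$ is a coideal. A nonzero coideal of $U(\g[u])$ contains a nonzero primitive element, that is, a nonzero element of $\g[u]$. But $\theta_1$ is injective on $\g[u]$. So the maps $\gr\pi_V$ have no common kernel, and the same is then true of the maps $\pi_V$.
\qed

\section{Main theorem: from Harish-Chandra modules to Yangian modules}\label{sect3}

\subsection{Preliminaries}

We keep the notation of section \ref{sect1.4}. The Langlands classification for $G$ reads as follows (see \cite[ch. IV]{BW} and \cite{V86}).

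\begin{itemize}
\item[(L1)] The module $I(\bm)$ has a unique irreducible quotient $Q(\bm)$, which occurs in it with multiplicity one. Every irreducible module is isomorphic to exactly one $Q(\bm)$. The composition factors of a product do not depend on the order of its terms. The product taken in the order opposite to that of $I(\bm)$ has $Q(\bm)$ as its unique irreducible submodule.

\item[(L2)] The infinitesimal character of $I(\bm)$ is the union of those of the members of $\bm$, as a multiset of complex numbers. Only finitely many $\bm$ have a given infinitesimal character.

\item[(L3)] There is a partial order such that every other composition factor of $I(\bm)$ is $Q(\bm')$ with $\bm'<\bm$.
\end{itemize}

\subsection{Tensor products and submodules}

\begin{proposition}\label{tens}
There is a natural isomorphism of $Y$-modules $F(M_1\times M_2)\simeq F(M_1)\otimes F(M_2)$.
\end{proposition}

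\begin{proof}
We induce from the parabolic subgroup with complexified Lie algebra $\lev\oplus\nn$. Thus $M:=M_1\times M_2$ consists of functions on $G$ that are equivariant on the left, and $G$ acts by right translations. Evaluation at the identity is a $(K_1\times K_2)$-equivariant map $\ev:M\to M_1\otimes M_2$, and
$$
\ev(\nn M)=0,\qquad \ev(Xf)=(X+\rho(X))\ev(f),\quad X\in\lev.
$$
As a $K$-module, $M$ is induced from $K_1\times K_2$. Also $S=S_1\otimes S_2$. By Frobenius reciprocity, $\ev\otimes1$ restricts to a linear bijection
$$
(M\otimes S)^K\to(M_1\otimes S_1)^{K_1}\otimes(M_2\otimes S_2)^{K_2}.
$$
If $f\in(M\otimes S)^K$, then $\II f=0$ and $(\ev\otimes1)(\nn Bf)=0$. Hence
$$
(\ev\otimes1)(bf)=\gamma(b)(\ev\otimes1)(f),\qquad b\in B^K.
$$
It remains to apply \eqref{compat}.
\end{proof}

\begin{proposition}\label{sub}
Suppose that $M$ has an infinitesimal character. Then every $Y$-submodule of $F(M)$ has the form $F(M')$. In particular, if $M$ is irreducible, then $F(M)$ is irreducible or zero.
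\end{proposition}

\begin{proof}
Let $H\subset F(M)$ be a $Y$-submodule. The center of $U(\gl(V))$ acts by scalars, so $B^KH=H$ by Theorem \ref{thmA}(ii). The subspace $BH\subset M\otimes S$ is stable under $B$ and $K$. Since $B$ contains $\End S$, it equals $M'\otimes S$ for a Harish-Chandra submodule $M'$. The surjection $B\otimes H\to BH$ is $K$-equivariant, and $K$ is reductive and acts trivially on $H$. Therefore $F(M')=(BH)^K=B^KH=H$.
\end{proof}

\subsection{Fundamental modules}

\begin{proposition}\label{fund}
The module $F(\de(l,\nu))$ is $L_{\kappa-l}(\nu)$ for $l<\kappa$, the trivial module for $l=\kappa$, and zero for $l>\kappa$. The two characters of $\GL(1,\R)$ with parameter $\nu$ go to the half-spin modules $L_{n-1}(\nu)$ and $L_n(\nu)$, as specified in section \ref{sect1.4}.
\end{proposition}

\begin{proof}
For $\GL(1,\HH)$ this follows from \eqref{howe} and \eqref{rankone}. For $\GL(1,\R)$ it follows from \eqref{rankone}, because $K=\{\pm1\}$ acts on $S=\Lambda W_+$ by parity.

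Let $G=\GL(2,\R)$, so that $\kappa=n-1$. The two isotropic lines of $V$ give another polarization of $E$. It identifies $S$ with $\Lambda W$, where $\g$ acts naturally and $\operatorname{SO}(2)$ acts on $\Lambda^iW$ with weight $i-n$. The restriction of $\de(l,\nu)$ to $\operatorname{O}(2)$ is induced from the sum of the characters $l+1,l+3,\dots$ of $\operatorname{SO}(2)$. So, as a $\g$-module,
\begin{equation}\label{KR}
F(\de(l,\nu))\simeq\Lambda^{\kappa-l}W\oplus\Lambda^{\kappa-l-2}W\oplus\cdots.
\end{equation}
This settles the cases $l\ge\kappa$. For $l<\kappa$, the module is irreducible by Proposition \ref{sub} and has highest weight $\varpi_{\kappa-l}$.

It remains to find its parameter. The scalar part of $\pp$ contributes $\nu x$ to $j(x)$. The traceless part shifts the weights of $\operatorname{SO}(2)$ by $\pm2$, so its contribution maps the first summand of \eqref{KR} to the second. The weight $\varpi_{\kappa-l}$ does not occur there. Hence $J(h)=\nu h$ on the highest vector.
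\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{lemma}\label{unique}
An admissible multiset $\bm$ is determined by $\bd(\bm)$ and its infinitesimal character.
\end{lemma}

\begin{proof}
We only have to recover the deleted members $\de(\kappa,\nu_1),\dots,\de(\kappa,\nu_r)$. By (L2), we know the element
$$
(t^{\kappa/2}+t^{-\kappa/2})(t^{\nu_1}+\dots+t^{\nu_r})
$$
of the integral group ring of the additive group $\C$. This ring has no zero divisors, so the second factor is determined.
\end{proof}

The functor $F$ is exact because $K$ is reductive. Thus (i) and (ii) follow from Propositions \ref{tens} and \ref{sub}. Propositions \ref{tens} and \ref{fund} give the value of $F(I(\bm))$ stated in (iii). If $\bm$ is not admissible, exactness then gives $F(Q(\bm))=0$.

For admissible $\bm$ we use induction on the order (L3), within a fixed infinitesimal character. The module $L(\bd(\bm))$ is a composition factor of $F(I(\bm))$. By exactness and Proposition \ref{sub}, it is isomorphic to $F(Q(\bm'))$ for some composition factor $Q(\bm')$ of $I(\bm)$. Suppose that $\bm'\ne\bm$. Then $\bm'<\bm$, so by induction $\bm'$ is admissible and $\bd(\bm')=\bd(\bm)$. This contradicts Lemma \ref{unique}. Hence $\bm'=\bm$, which proves (iii).

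For (iv), apply $F$ to a composition series of $I(\bm)$. The factors with admissible parameters survive and the others vanish. By Lemma \ref{unique}, nonisomorphic surviving factors have nonisomorphic images.
\qed

\section{Irreducible characters of $Y(\spp_{2n})$}\label{sect4}

\subsection{Preliminaries}

Here $G=\GL(N/2,\HH)$. Let $\la=(\la_1,\dots,\la_N)$ satisfy $\la_r-\la_{r+1}\in\Z_{\ge0}$. For a fixed-point-free involution $y$, let $\bm(y,\la)$ be the multiset of basic modules with infinitesimal characters $\{\la_r,\la_{y(r)}\}$, $r<y(r)$. Let $I_{y,\la}$ be the class of $I(\bm(y,\la))$ in the Grothendieck group. If $\la_r=\la_{y(r)}$ for some $r$, then $\bm(y,\la)$ is undefined, and we put $I_{y,\la}:=0$.

We use two standard results.

\begin{itemize}
\item[(V1)] (Vogan \cite{V83}, Lusztig--Vogan \cite{LV}.) If the $\la_r$ are distinct, then for all $z$,
\begin{equation}\label{vogan}
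[Q(\bm(z,\la))]=\sum_y(-1)^{c(y)-c(z)}P_{y,z}(1)\,I_{y,\la}.
\end{equation}
No nontrivial local systems occur, since the stabilizers of flags in $\Sp(V)$ are connected. The open orbit corresponds to the finite-dimensional module.

\item[(V2)] (Translation principle \cite[ch. 7]{V81}.) Let $\la^0$ be another such sequence, with distinct entries and $\la^0-\la\in\Z^N$. Translation from $\la^0$ to $\la$ is an exact functor. It takes $I_{y,\la^0}$ to $I_{y,\la}$, and irreducible modules to irreducible modules or zero.
\end{itemize}

Every $\bm$ with infinitesimal character $\la$ equals $\bm(y,\la)$ for some $y$. The involutions $y$ giving the same $\bm$ lie in one double coset of the stabilizer of $\la$ in $\mathfrak S_N$. The longest element of this double coset is one of them, and we denote it by $z(\bm)$.

\begin{lemma}\label{sing}
Formula \eqref{vogan} holds for arbitrary $\la$ and $z=z(\bm)$.
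\end{lemma}

\begin{proof}
This is also standard, but we include the argument to fix the labels. Let $Q'(\bm)$ be the translate of $Q(\bm(z(\bm),\la^0))$. By (V1) and (V2), its class is the right-hand side of \eqref{vogan}. If $y\ne z$ and $P_{y,z}\ne0$, then $\ell(y)>\ell(z)$. So $[Q'(\bm)]$ equals $[I(\bm)]$ plus a combination of classes $[I(\bm')]$ with $\ell(z(\bm'))>\ell(z(\bm))$.

The classes $[I(\bm)]$ are linearly independent by (L1) and (L3). Hence the modules $Q'(\bm)$ are nonzero, irreducible, and distinct, and $Q'(\bm)$ occurs in $I(\bm)$. Thus $Q'(\bm)=Q(\theta(\bm))$ for a permutation $\theta$ of a finite set, and $\theta(\bm)\le\bm$ by (L3). Such a permutation is the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Let $\bm$ consist of the modules $\de(n+1-i,\nu)$ with $(i,\nu)\in\bd$, so that $F(Q(\bm))=L(\bd)$. If $\bd$ is integral, then Propositions \ref{tens} and \ref{fund} give
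$$
F(I_{y,\la})=\prod_{r<y(r)}\chi(\la_r,\la_{y(r)}).
$$
By (L1), the order of the factors is immaterial. Applying $F$ to the formula of Lemma \ref{sing}, we obtain \eqref{char}.

In general, let $\bm_1,\dots,\bm_p$ correspond to the maximal integral parts of $\bd$. If $\de$ and $\de'$ belong to different parts, then only one multiset has the infinitesimal character of $\de\times\de'$. By (L1), the modules $\de\times\de'$ and $\de'\times\de$ are therefore irreducible and isomorphic. Hence $I(\bm)\simeq I(\bm_1)\times\dots\times I(\bm_p)$, and similarly for the products in the opposite order.

It follows that $Q(\bm_1)\times\dots\times Q(\bm_p)$ is a quotient of $I(\bm)$ and a submodule of the opposite product. So it has $Q(\bm)$ as its unique irreducible quotient and its unique irreducible submodule, with multiplicity one. Thus it equals $Q(\bm)$. Now apply Proposition \ref{tens}.
\qed

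\section{Examples and applications}\label{sect5}

\subsection{First application: restriction to $\spp_{2n}$}

The $\g$-structure of an irreducible $Y$-module can be read off from the $K$-types of a Harish-Chandra module.

\begin{corollary}\label{branch}
Let $\g=\spp_{2n}$ and let $\bm$ be admissible. In the notation of \eqref{howe},
$$
L(\bd(\bm))\big|_\g\simeq\bigoplus_\mu\Hom_K\bigl(V^K_\mu,Q(\bm)\bigr)\otimes V^\g_{\mu^\dagger}.
$$
\end{corollary}

\begin{proof}
Combine Theorem \ref{thmB}(iii) with \eqref{howe} and the self-duality of $V^K_\mu$.
\end{proof}

\subsection{Second application: a Pfaffian formula}

Extend $\chi$ by $\chi(b,a):=-\chi(a,b)$.

\begin{corollary}\label{pf}
Let $\g=\spp_{2n}$. Suppose that $\la_r-\la_{r+1}\in\Z_{>0}$ for all $r$, and that $\la_{2s-1}-\la_{2s}\le n+1$ for all $s$. Let $M_\la$ be the finite-dimensional irreducible $\gl_N$-module with infinitesimal character $\la$. Then $F(M_\la)$ is an irreducible $Y$-module, and
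$$
[F(M_\la)]=\operatorname{Pf}\bigl(\chi(\la_r,\la_s)\bigr)_{r,s=1}^N.
$$
Its restriction to $\g$ is given by the branching rule from $\GL_N$ to $\Sp_N$.
\end{corollary}

\begin{proof}
The module $M_\la$ corresponds to the open orbit $z=(12)(34)\cdots$, and $\bm(z,\la)$ is admissible. The flag variety is smooth, so $P_{y,z}=1$ for all $y$. If $y$ is drawn as a matching, then $c(y)$ is the number of crossings plus twice the number of nestings. Hence $(-1)^{c(y)}$ is the sign of $y$ in the Pfaffian. Now apply $F$ to \eqref{vogan} and use Corollary \ref{branch}.
\end{proof}

\begin{example}
If $M_\la$ is trivial, then $F(M_\la)$ is the Kirillov--Reshetikhin module, which is irreducible over $\g$ with highest weight $\frac N2\varpi_n$. In this case the formula is the Pfaffian solution of the $T$-system found in \cite{KNH}. For $N=4$ it gives the dimension $5\cdot5-4\cdot4+1\cdot5=14$ when $n=2$, and $14\cdot14-14\cdot14+6\cdot14=84$ when $n=3$.
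\end{example}

\subsection{Third application: parabolic induction for real groups}

Any given irreducible Harish-Chandra module survives under $F$ once $n$ is large. So results can also be carried from Yangians to real groups.

We use a theorem of Hernandez \cite{H10}: a tensor product of finite-dimensional irreducible modules over a quantum loop algebra, with $q$ not a root of unity, is irreducible if and only if the product of every two of its factors is irreducible. The same holds for $Y$ by the equivalence of Gautam and Toledano Laredo \cite{GTL}. Indeed, for a suitable $q$ this equivalence applies to any given finite set of irreducible $Y$-modules and to their tensor products, and it respects $q$-characters. Hence it preserves the lengths of these products.

\begin{corollary}
Let $D$ be $\R$ or $\HH$, and let $M_1,\dots,M_p$ be irreducible Harish-Chandra modules over general linear groups over $D$. Then $M_1\times\dots\times M_p$ is irreducible if and only if $M_r\times M_s$ is irreducible for all $r<s$.
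\end{corollary}

\begin{proof}
Choose $n$ so large that the $M_r$ and all composition factors of the products in the statement have admissible parameters. By Theorem \ref{thmB}, the functor $F$ preserves the lengths of these modules and turns induction into tensor product. Apply the theorem of Hernandez to $F(M_1),\dots,F(M_p)$.
\end{proof}

\end{document}
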